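# The critical density of the Poisson sandpile in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Abelian sandpile on $\mathbb Z^d$, a site with at least $2d$ grains topples by sending one grain to each neighbor. A configuration is stabilizable if every site topples finitely many times. For independent Poisson heights, the critical mean for stabilizability is known to lie between $d$ and $2d-1$. We prove that it is at most $d+(1+o(1))\sqrt{d\log d}$, and hence asymptotic to $d$. The same leading order holds for all unbounded height distributions with standard deviation $o(d)$. The proof treats each level set of the odometer as a bootstrap percolation process among obstacles, and shows that the damage caused by the obstacles does not accumulate from one level to the next.

## 1. Introduction

A *sandpile* is a function $\eta:\mathbb Z^d\to\mathbb Z$, and $\eta(x)$ is the *height*, or number of grains, at $x$. At each time step, every site of height at least $2d$ *topples*: it loses $2d$ grains and each of its neighbors gains one. The sandpile is *stabilizable* if each site topples finitely many times. In that case the *odometer* $u$, which counts the topplings at each site, satisfies

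$$
\eta+\Delta u\le 2d-1,\qquad\text{where }\ \Delta u(x)=\sum_{y\sim x}\big(u(y)-u(x)\big). \tag{1.1}
$$

We call any function $u:\mathbb Z^d\to\{0,1,2,\dots\}$ that satisfies (1.1) *stabilizing*, and we say that $\eta$ *explodes* if it has no stabilizing function. A sandpile that explodes is not stabilizable, and it still explodes after grains are added. The model originates in [BTW]; see [FMR, FLP] for its basic theory on infinite lattices.

When the heights are independent Poisson variables with mean $\lambda$, the *critical density* is

$$
\lambda_c(d)=\sup\{\lambda:\eta\text{ is almost surely stabilizable}\}.
$$

A translation invariant ergodic sandpile with nonnegative heights is almost surely stabilizable if its mean height is below $d$, and almost surely not stabilizable if its mean height is above $2d-1$ ([FR, MQ]; see [FMR, Theorem 3.1]). Therefore

$$
d\le\lambda_c(d)\le 2d-1. \tag{1.2}
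$$

Between these values the mean alone does not decide stabilizability [FR, FLP, LMPU]. Fey, Meester and Redig [FMR, Section 5] asked whether the upper bound can be improved at all for families such as the Poisson one; see also the survey [Mor]. The related threshold on finite tori is studied in [FLW]. To our knowledge, no bound of the form $\lambda_c(d)\le(2-\epsilon)d$ has been proved. We determine the asymptotics of the critical density.

**Theorem 1.1.** *For all sufficiently large $d$,*

$$
d\le\lambda_c(d)\le d+\sqrt{d\log d}+14\sqrt d .
$$

*In particular, $\lambda_c(d)\sim d$ as $d\to\infty$.*

We do not determine the order of $\lambda_c(d)-d$. The upper bound uses little about the Poisson distribution, and follows from the next result.

**Theorem 1.2.** *There is an absolute constant $d_0$ with the following property. Assume that $d\ge d_0$ and that $b$ is an integer with $\sqrt d\le b\le d/12$. If the heights are i.i.d. and nonnegative, with*

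$$
\mathbb P(\eta(0)<d+12b)\le\frac{b}{40d}\qquad\text{and}\qquad \mathbb P(\eta(0)\ge 3d)>0,
$$

*then $\eta$ explodes almost surely.*

For example, fix $\epsilon\in(0,1)$ and consider unbounded height distributions with mean at least $(1+\epsilon)d$ and variance $o(d^2)$. By Chebyshev's inequality, the theorem applies for large $d$ with $b=\lfloor\epsilon d/24\rfloor$. Thus all such families have their transition at mean $(1+o(1))d$.

The core of the paper is a statement in a fixed dimension. It concerns a set $O$ of *obstacles*, where the height may be low, and a set $S$ of *seeds*, where it is high.

**Theorem 1.3.** *Assume that $d\ge20$ and $p>0$, and let $O$ and $S$ be independent random subsets of $\mathbb Z^d$. Suppose that $S$ contains each site independently with probability $p$. Suppose that the restrictions of $O$ to any two sets at $\ell^\infty$-distance more than $2d$ are independent, and that $\mathbb P(x\in O)\le d^{-100d^2}$ for all $x$. Then, almost surely, every sandpile $\eta$ such that*

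$$
\eta\ge-d\ \text{ on }\mathbb Z^d,\qquad \eta\ge d+16\ \text{ off }O,\qquad \eta\ge 2d\ \text{ on }S\setminus O \tag{1.3}
$$

*explodes.*

The allowed density of obstacles does not depend on $p$, so seeds may be far rarer than obstacles.

Explosions have previously been obtained from bootstrap percolation [FR, FLP], by showing that every site can be toppled once. This is impossible for Poisson heights: if no site topples more than once, then two adjacent empty sites never topple. We therefore work with all the level sets $\{u\le m\}$ of a stabilizing function $u$.

The growth step of our proof resembles the method that Gravner and Sivakoff [GS] used for bootstrap percolation on products of a cycle and a Hamming plane. They test each copy of one factor for internal spanning at a lowered threshold. A copy that passes the test is filled as soon as an adjacent copy is, so one nucleus suffices to fill the product [GS, Lemma 4.1]. Growth by layers goes back to van Enter [vEn] and Schonmann [Sch]. We apply this scheme to a box, viewed as the product of a path and a box of lower dimension. Because of the obstacles, a layer can only be spanned outside an exceptional set. We show that each exceptional set shrinks back into one that is fixed in advance. This happens twice: as layers are added to a box, and as $m$ increases. The second case needs a barrier for the Laplacian, and is the main new step.

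Several other ingredients have precedents. Bootstrap percolation among obstacles was introduced in [GM], and oriented surfaces were used to guide it, for threshold two, in [GH]. Our decomposition of the obstacles into scales follows Gács [Gac]. The deformed simplices that enclose them are in the spirit of [Too, BBPS]. One-dimensional toppling profiles appear in [FLP], and barriers assembled from local pieces appear in [DDS]. The counting argument of Section 5 is of a type used for majority bootstrap percolation [BBM, KP].

Section 2 describes the geometry of the obstacles. Section 3 confines the finite components of level sets, and Section 4 excludes infinite ones. Section 5 reduces the density of low sites when $d$ is large. Theorems 1.1–1.3 are proved in Section 6.

## 2. Preliminary results

Throughout Sections 2–4 we assume the hypotheses of Theorem 1.3. We write $|x|$ for the $\ell^\infty$-norm and $B(x,r)=\{y\in\mathbb Z^d:|y-x|\le r\}$. Distances and diameters refer to this norm unless stated otherwise, while neighbors and components refer to the nearest-neighbor graph. Our scales are

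$$
\gamma_k=d^{3\cdot 8^k},\qquad \ell_k=\gamma_k^{2d}\qquad(k\ge0),
$$

so that $\ell_{k+1}=\ell_k^8$. We also set $\ell_{-1}=0$.

### 2.1. Covering the obstacles

**Lemma 2.1.** *Almost surely, there are sets $P_0,P_1,\ldots\subset\mathbb Z^d$, determined by $O$, such that:*

1. *$O\subset\bigcup_k\bigcup_{a\in P_k}B(a,\ell_k)$;*
2. *for $a\in P_k$, the ball $B(a,\ell_k^7)$ contains at most $15$ sites of $P_k$; and*
3. *$P_k\cap B(0,\ell_k^6)=\emptyset$ for all large $k$.*

*Proof.* Let $O_0=O$. Let $O_{k+1}$ consist of those $x\in O_k$ for which $O_k\cap B(x,\ell_k^7)$ contains $16$ sites at mutual distances greater than $\ell_k$.

The event $\{x\in O_k\}$ depends only on $O$ within distance $\sum_{j<k}\ell_j^7\le\ell_k/4$ of $x$. These events are therefore independent for sites at mutual distances greater than $\ell_k$. Thus $q_k=\sup_x\mathbb P(x\in O_k)$ satisfies

$$
q_{k+1}\le\big((3\ell_k^7)^dq_k\big)^{16}\le\big(\ell_k^{8d}q_k\big)^{16}.
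$$

Since $q_0\le d^{-96d^2}=\ell_0^{-16d}$, induction gives $q_k\le\ell_k^{-16d}$. By the Borel–Cantelli lemma, almost surely $O_k\cap B(0,\ell_k^6)=\emptyset$ for all large $k$. In particular, $\bigcap_kO_k=\emptyset$.

Let $P_k$ be a maximal subset of $O_k\setminus O_{k+1}$ with mutual distances greater than $\ell_k$, chosen greedily in a fixed order. Maximality gives (1), the definition of $O_{k+1}$ gives (2), and (3) was shown above. ∎

Until the end of Section 4 we fix $O$ and the sets $P_k$, so that only $S$ is random. Put

$$
Y_k=\bigcup_{j\le k}\ \bigcup_{a\in P_j}B(a,\ell_j^5),\qquad Y_{-1}=\emptyset,\qquad Y=\bigcup_kY_k.
$$

Lemma 2.1(2) has the following consequence.

$$
\text{A set of diameter at most }\ell_k^7/2\text{ meets at most 15 of the balls }B(a,\ell_k^5),\ a\in P_k. \tag{2.1}
$$

### 2.2. Enclosures

Given an orientation $\sigma\in\{-1,1\}^d$, the *$\sigma$-neighbors* of $x$ are the $d$ sites $x+\sigma_ie_i$. Define

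$$
v_0=\sigma,\qquad v_i=\sigma-(d+1)\sigma_ie_i\quad(1\le i\le d),\qquad N_\sigma(x)=\max_{0\le i\le d}\langle v_i,x\rangle .
$$

Each $v_i$ has $\ell^1$-norm at most $2d-1$, so $N_\sigma$ is $2d$-Lipschitz. The $v_i$ sum to zero, so each $\langle v_i,x\rangle$ lies in $[-dN_\sigma(x),N_\sigma(x)]$. Since $(d+1)\sigma_ix_i=\langle v_0-v_i,x\rangle$, we obtain

$$
|x|\le N_\sigma(x)\le 2d|x|. \tag{2.2}
$$

The sublevel sets of $N_\sigma$ are simplices. We now deform them so that their boundaries avoid $Y_k$.

**Lemma 2.2.** *For every $k\ge-1$, $a\in\mathbb Z^d$, $R\ge0$ and orientation $\sigma$, there is a set $C\subset\mathbb Z^d$ such that:*

1. *$\{x:N_\sigma(x-a)\le R-\ell_k^6\}\subset C\subset\{x:N_\sigma(x-a)\le R+\ell_k^6\}$;*
2. *no edge between $C$ and its complement has an endpoint in $Y_k$; and*
3. *every site outside $C$ has at most one $\sigma$-neighbor in $C$.*

*Proof.* By Lemma 2.1(2), greedy coloring splits each $P_j$ into $15$ classes, with mutual distances greater than $\ell_j^7$ within each class. Give the $c$th class of $P_j$ the *amplitude* $w=4^{c+1}d\ell_j^5$, for $1\le c\le15$. List the classes with $j\le k$ in order of decreasing amplitude. Each amplitude is at least four times the next.

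Fix $i\in\{0,\dots,d\}$. Start with the function $\langle v_i,x-a\rangle-R$ and modify it once for each class in the list. For a class of $P_j$ with amplitude $w$, and for each site $z$ in this class, add the function

$$
x\mapsto\pm\,w\,\big(1-2|x-z|/\ell_j^7\big)_+ .
$$

The sign is that of the current value at $z$, and is $+$ if this value is zero. The functions added for one class have disjoint supports. Their sum is bounded by $w$ in absolute value and is $2w\ell_j^{-7}$-Lipschitz. After this step the value at $z$ has absolute value at least $w$, and the later classes change it by at most $w/3$.

Call the final function $\tau_i$. The total modification is at most $\frac43\,4^{16}d\,\ell_k^5\le\ell_k^6$ in absolute value. Its Lipschitz constant is at most $\frac83\,4^{16}d\sum_{j\ge0}\ell_j^{-2}\le1/2$. Let

$$
C=\{x:\tau_i(x)\le0\text{ for all }0\le i\le d\}.
$$

The first bound gives (1).

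By the second bound, $\tau_i$ is $2d$-Lipschitz. For $z\in P_j$ with $j\le k$, we have $|\tau_i(z)|\ge\frac23\cdot16d\ell_j^5>2d(\ell_j^5+1)$. Hence every $\tau_i$ has constant sign on $B(z,\ell_j^5+1)$, which gives (2).

Finally, if $x\notin C$, then $\tau_i(x)>0$ for some $i$. For $j\in\{1,\dots,d\}\setminus\{i\}$, we have $\tau_i(x+\sigma_je_j)\ge\tau_i(x)+1/2>0$. This gives (3). ∎

**Lemma 2.3.** *Every component of $Y_k$ has diameter at most $4\ell_k^6$.*

*Proof.* For $a\in Y_k$, apply Lemma 2.2 with $R=\ell_k^6$. Then $a\in C\subset B(a,2\ell_k^6)$ by (2.2), and property (2) shows that the component of $a$ lies in $C$. ∎

## 3. Finite components of level sets

In this section we show that a finite component of $\{u\le m\}$ must lie in

$$
D=\bigcup_k\bigcup_{a\in P_k}B(a,\ell_k^4-1),
$$

a set that depends on neither $u$ nor $m$.

We first explain the idea. Suppose $u-g$ has a local minimum at $x$. Since $u$ takes integer values, $\Delta u(x)\ge\sum_{y\sim x}\lceil g(y)-g(x)\rceil$. If $g$ is linear with small positive slopes, this sum equals $d$, and a site of height at least $d$ violates (1.1). We will modify $g$ near the obstacles so that the sum is large on $O$ and loses at most $16$ elsewhere. Each modification is the minimum of a profile in the last coordinate and a staircase whose steps avoid the smaller scales.

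**Lemma 3.1.** *For every $k\ge0$ and $a\in P_k$, there are functions $\psi_a,\chi_a:\mathbb Z^d\to[0,\infty)$ with the following properties.*

1. *The function $\psi_a(x)$ depends only on $x_d$, and*
$$
\psi_a(x+e_d)+\psi_a(x-e_d)-2\psi_a(x)\le 2/\gamma_k-4d\,\mathbf 1_{B(a,\ell_k)}(x).
$$
2. *We have $\chi_a\ge\psi_a$ on $B(a,\ell_k)$, and $\chi_a=0$ off $B(a,\ell_k^4-1)$.*
3. *For every $x$, we have $\chi_a(y)-\chi_a(x)\le1/60$ for all $y\sim x$, and $\chi_a(x+e_i)>\chi_a(x)$ for at most one $i$.*
4. *If $\chi_a(y)\ne\chi_a(x)$ for some $y\sim x$, then $x\in B(a,\ell_k^4)\setminus Y_{k-1}$.*

*Proof.* Write $\ell=\ell_k$, $\gamma=\gamma_k$ and $t=x_d-a_d$, and let

$$
\psi_a(x)=\ell^2\gamma^2+\frac{t^2}{\gamma}-2d\sum_{j=-\ell}^{\ell}|t-j| .
$$

Its second difference in $t$ is $2/\gamma-4d\,\mathbf 1\{|t|\le\ell\}$, which gives (1). The sum over $j$ is at most $3\ell(|t|+\ell)$, and $t^2/\gamma-6d\ell|t|\ge-9d^2\ell^2\gamma$. Therefore

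$$
\psi_a\ge\ell^2(\gamma^2-9d^2\gamma-6d)\ge0,
$$

as $\gamma\ge d^3$. On $B(a,\ell)$ we have $\psi_a\le2\ell^2\gamma^2$.

Let $\sigma=(1,\dots,1)$ and $M=120\ell^2\gamma^2$. For $1\le j\le M$, let $C_j$ be given by Lemma 2.2 with scale index $k-1$, center $a$ and $R=R_j=(2d+4j)\ell$. Define

$$
\chi_a=\frac1{60}\sum_{j=1}^M\mathbf 1_{C_j}.
$$

Since $\ell_{k-1}^6\le\ell$, Lemma 2.2(1) and (2.2) give

$$
B(a,\ell)\subset C_j\subset B\big(a,(2d+4M+1)\ell\big)\subset B(a,\ell^4-1).
$$

This proves (2).

If $x$ is an endpoint of an edge between $C_j$ and its complement, then $|N_\sigma(x-a)-R_j|\le\ell+2d<2\ell$. For a given $x$, this holds for at most one $j$. Now (3) follows from Lemma 2.2(3), and (4) follows from Lemma 2.2(2). ∎

Define

$$
\phi=\sum_k\sum_{a\in P_k}\min(\psi_a,\chi_a).
$$

By Lemma 2.1(3), only finitely many terms are nonzero at each site. The function $\phi$ is nonnegative and vanishes off $D$.

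**Lemma 3.2.** *Let $0<\epsilon<1/2$ and $g(x)=\epsilon(x_1+\dots+x_d)-\phi(x)$. Then, for every $x$,*

$$
\sum_{y\sim x}\lceil g(y)-g(x)\rceil\ge d-16+4d\,\mathbf 1_O(x).
$$

*Proof.* Fix $x$. For $a\in P_k$, put $f_a=\psi_a$ if $x\in B(a,\ell_k^4)$ and $\psi_a(x)\le\chi_a(x)$. Otherwise put $f_a=\chi_a$. In both cases $f_a\ge\min(\psi_a,\chi_a)$, with equality at $x$. Hence, for $y\sim x$,

$$
g(y)-g(x)\ge\epsilon\sum_{i=1}^d(y_i-x_i)-\sum_k\sum_{a\in P_k}\big(f_a(y)-f_a(x)\big). \tag{3.1}
$$

Call $a$ *active* if $f_a=\chi_a$ and $\chi_a(y)\ne\chi_a(x)$ for some $y\sim x$. If $a\in P_k$ is active, then $x\in Y_k\setminus Y_{k-1}$ by Lemma 3.1(4). This determines $k$, so by (2.1) at most $15$ sites are active.

First consider the directions $i<d$. In these directions only the active terms contribute to the double sum in (3.1). By Lemma 3.1(3),

$$
g(x\pm e_i)-g(x)\ge-\epsilon-15/60>-1,
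$$

so both ceilings are nonnegative. Moreover, $g(x+e_i)-g(x)\ge\epsilon>0$ for all but at most $15$ values of $i$. These directions therefore contribute at least $d-1-15$.

Now consider direction $d$. By (2.1), for each $k$ at most $15$ sites $a\in P_k$ have $f_a=\psi_a$. If $x\in O$, then $x\in B(a,\ell_k)$ for some $k$ and $a\in P_k$, and for this site $f_a=\psi_a$ by Lemma 3.1(2). Adding (3.1) for $y=x+e_d$ and $y=x-e_d$ gives

$$
g(x+e_d)+g(x-e_d)-2g(x)\ge-\frac{30}{60}-\sum_{k\ge0}\frac{30}{\gamma_k}+4d\,\mathbf 1_O(x)>-1+4d\,\mathbf 1_O(x).
$$

The sum of the two corresponding ceilings is an integer no smaller than the left side. It is therefore at least $4d\,\mathbf 1_O(x)$. ∎

**Lemma 3.3.** *Assume that $\eta$ satisfies (1.3) and that $u$ is stabilizing for $\eta$. For every integer $m$, each finite component of $\{u\le m\}$ is contained in $D$.*

*Proof.* Suppose that a finite component $F$ contains a site $x_0\notin D$. Let $\partial F$ be the set of sites outside $F$ with a neighbor in $F$. Then $u+\phi\le m$ at $x_0$, while $u+\phi\ge m+1$ on $\partial F$.

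Take $g$ as in Lemma 3.2, with $\epsilon$ so small that $\epsilon(x_1+\dots+x_d)$ varies by less than $1$ on $F\cup\partial F$. The minimum of $u-g$ over $F\cup\partial F$ is then attained at some $x\in F$. For each $y\sim x$, the integer $u(y)-u(x)$ is at least $g(y)-g(x)$. By Lemma 3.2 and (1.3),

$$
\eta(x)+\Delta u(x)\ge\eta(x)+d-16+4d\,\mathbf 1_O(x)\ge2d .
$$

This contradicts (1.1). ∎

## 4. Almost spanning: sufficient condition

We now study a single level. Each reduction in dimension will lower the threshold by one and enlarge the obstacles. For $15\le n\le d$, let

$$
X_n=\bigcup_k\bigcup_{a\in P_k}B\big(a,\ell_k^4\gamma_k^{d-n}\big).
$$

Then $X_d\subset X_{d-1}\subset\dots\subset X_{15}\subset Y$. The set $X_d$ contains $O$, $D$ and all neighbors of $D$.

A *box* is a product of $d$ finite intervals of integers. Its *dimension* is the number of factors with more than one point, and its *sides* are the cardinalities of these factors. Let $Q$ be a box of dimension $n\ge16$, or let $Q=\mathbb Z^d$ and $n=d$. We call $H\subset Q$ *blocked in $Q$* if every $x\in H\setminus X_n$

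- lies outside $S$, and
- has fewer than $n-16$ neighbors in $Q\setminus H$.

An example is the set of sites that are never occupied by bootstrap percolation on $Q$ with threshold $n-16$, started from $(S\cap Q)\setminus X_n$, when sites of $X_n$ may not become occupied. If $H$ is blocked in $Q$, and $Q'\subset Q$ is a box of the same dimension, then $H\cap Q'$ is blocked in $Q'$.

The next lemma prevents the exceptional sets from growing as layers are added.

**Lemma 4.1.** *For $16\le n\le d$ there is a set $Z_n$, not depending on $S$, with the following properties.*

1. *We have $X_n\subset Z_n$, and $X_{n-1}$ contains $Z_n$ and all its neighbors.*
2. *Let $H$ be blocked in an $n$-dimensional box $Q$ with smallest side $L$. Then every component of $H$ with diameter less than $L-1$ is contained in $Z_n$.*

*Proof.* Fix an orientation $\sigma$. For $a\in P_k$, put $r=\ell_k^4\gamma_k^{d-n}$. Let $C_a$ be given by Lemma 2.2 with scale index $k-1$, center $a$ and $R=2dr+\ell_k$. By (2.2),

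$$
B(a,r)\subset C_a\subset B(a,2dr+2\ell_k)\subset B(a,\gamma_kr-1).
$$

Let $T_\sigma$ be the union of the sets $C_a$ over all $k$ and $a\in P_k$, and let $Z_n=\bigcup_\sigma T_\sigma$. Then $X_n\subset T_\sigma$ for each $\sigma$, and (1) holds.

Suppose that $x\notin T_\sigma$ has a neighbor in $C_a$, where $a\in P_k$. Then $x\in B(a,\ell_k^5)\subset Y_k$, and $x\notin Y_{k-1}$ by Lemma 2.2(2). This determines $k$, and by (2.1) there are at most $15$ such sites $a$. By Lemma 2.2(3), every $x\notin T_\sigma$ thus has at most $15$ $\sigma$-neighbors in $T_\sigma$.

Let $F$ be a component as in (2). In each of the $n$ directions of $Q$, the set $F$ misses one of the two faces. We may therefore choose $\sigma$ so that each site of $F$ has $n$ $\sigma$-neighbors in $Q$.

If $F\not\subset T_\sigma$, take $x\in F\setminus T_\sigma$ that maximizes $\langle\sigma,x\rangle$. At least $n-15$ of its $\sigma$-neighbors lie in $Q\setminus T_\sigma$. None of them is in $H$, since it would then be in $F$, contrary to the choice of $x$. As $x\notin X_n$, this contradicts the assumption that $H$ is blocked. ∎

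We call an $n$-dimensional box $Q$ *almost internally spanned* (*AIS*) if every set blocked in $Q$ is contained in $Z_n$. This is an increasing event that depends only on $S\cap Q$. It always holds if $n=16$, and it holds if $Q\subset S$.

Put $L_{k,n}=\ell_k^6\gamma_k^n$. A *$(k,n)$-box* is an $n$-dimensional box that

- has all sides between $L_{k,n}$ and $\ell_{k+2}$, and
- is disjoint from $B(a,\ell_j^5)$ for all $j>k$ and $a\in P_j$.

Such a box $Q$ satisfies $Q\cap Y\subset Y_k$. The following lemma is our counterpart of [GS, Lemma 4.1].

**Lemma 4.2.** *Let $Q$ be a $(k,n)$-box with $n\ge17$. Assume that:*

1. *every $(k,n-1)$-box contained in $Q$ is AIS; and*
2. *$Q$ contains an $n$-dimensional AIS box with all sides at least $L_{k,n-1}$.*

*Then $Q$ is AIS.*

*Proof.* Let $Q'$ be a box as in (2) that is maximal under inclusion, and suppose that $Q'\ne Q$. Then we can add a layer $\Gamma\subset Q$ to a face of $Q'$ and obtain a larger box $Q''=Q'\cup\Gamma$. The layer is a $(k,n-1)$-box, so it is AIS. We will show that $Q''$ is AIS, which contradicts maximality.

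Let $H$ be blocked in $Q''$. Then $H\cap Q'\subset Z_n$. Consider $x\in(H\cap\Gamma)\setminus X_{n-1}$. Since $x\notin X_n$, it lies outside $S$ and has fewer than $n-16$ neighbors in $Q''\setminus H$. By Lemma 4.1(1), its neighbor in $Q'$ is not in $Z_n$, hence not in $H$. So $x$ has fewer than $(n-1)-16$ neighbors in $\Gamma\setminus H$. This shows that $H\cap\Gamma$ is blocked in $\Gamma$, and therefore $H\cap\Gamma\subset Z_{n-1}$.

It follows that $H\subset Q\cap Y\subset Y_k$. By Lemma 2.3, every component of $H$ has diameter at most $4\ell_k^6<L_{k,n-1}-1$. Lemma 4.1(2) now gives $H\subset Z_n$. ∎

Let $\pi_{k,n}$ be the supremum of $\mathbb P(Q\text{ is not AIS})$ over all $(k,n)$-boxes $Q$, or $0$ if there are none.

**Lemma 4.3.** *For $16\le n\le d$ there is a $c>0$ such that $\pi_{k,n}\le e^{-c\gamma_k}$ for all large $k$.*

*Proof.* We use induction on $n$, starting from $\pi_{k,16}=0$. Let $n\ge17$ and $k\ge1$, and let $Q$ be a $(k,n)$-box.

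There are at most $\ell_{k+2}^{2d}=\gamma_k^{256d^2}$ boxes in $Q$. So condition (1) of Lemma 4.2 fails with probability at most

$$
\epsilon_k=\gamma_k^{256d^2}\pi_{k,n-1}.
$$

By the induction hypothesis, $\epsilon_k\le e^{-c'\gamma_k}$ for some $c'>0$ and all large $k$.

For condition (2), place in $Q$ a row of $\gamma_k$ consecutive disjoint $n$-dimensional cubes of side $L_{k,n-1}$. The row has diameter at most $L_{k,n}\le\ell_k^7/2$. By (2.1), it meets at most $15$ balls $B(a,\ell_k^5)$ with $a\in P_k$, and each of these meets at most two of the cubes. Since $L_{k-1,n}\le L_{k,n-1}\le\ell_{k+1}$, at least $\gamma_k-30\ge\gamma_k/2$ of the cubes are $(k-1,n)$-boxes. The events that they are AIS are independent. So condition (2) fails with probability at most $\pi_{k-1,n}^{\gamma_k/2}$.

Both conditions are increasing events. Lemma 4.2 and the Harris–FKG inequality give, for all large $k$,

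$$
1-\pi_{k,n}\ge(1-\epsilon_k)\big(1-\pi_{k-1,n}^{\gamma_k/2}\big). \tag{4.1}
$$

Choose $k_0$ so that (4.1) holds and $\epsilon_k\le1/2$ for all $k>k_0$. A box contained in $S$ is AIS, so $1-\pi_{k_0,n}\ge p^{\ell_{k_0+2}^d}$. The right side of (4.1) is at least $(1-\epsilon_k)(1-\pi_{k-1,n})$. Hence, for all $k\ge k_0$,

$$
1-\pi_{k,n}\ge\delta:=p^{\ell_{k_0+2}^d}\prod_{j>k_0}(1-\epsilon_j)>0 .
$$

A second use of (4.1) gives $\pi_{k,n}\le\epsilon_k+(1-\delta)^{\gamma_k/2}$ for $k>k_0$, which completes the induction. ∎

**Lemma 4.4.** *We have $Y\ne\mathbb Z^d$. Almost surely, every set that is blocked in $\mathbb Z^d$ has only finite components.*

*Proof.* By Lemma 2.1(3), $Q_k=B(0,\ell_k^7)$ is a $(k,d)$-box for all large $k$. By Lemma 2.3, the components of $Q_k\cap Y$ then have diameter at most $4\ell_k^6$. In particular, $Y\neq\mathbb Z^d$.

By Lemma 4.3 and the Borel–Cantelli lemma, almost surely $Q_k$ is AIS for all large $k$. On this event, let $H$ be blocked in $\mathbb Z^d$ and let $x\in H$. For large $k$ we have $H\cap Q_k\subset Z_d\subset Y$, so the component of $x$ in $H\cap Q_k$ lies in $B(x,4\ell_k^6)$. For large $k$ this ball does not meet the boundary of $Q_k$. That component is therefore the entire component of $x$ in $H$. ∎

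## 5. Removing low sites in high dimensions

Under the hypotheses of Theorem 1.2, low sites are far too common for Theorem 1.3 to apply directly. We correct this by running topplings backwards at the low sites, in eleven rounds.

**Lemma 5.1.** *Assume that $d$ is larger than an absolute constant, and that $b$ is an integer with $\sqrt d\le b\le d/12$. Let $\eta_0$ have i.i.d. nonnegative heights with $\mathbb P(\eta_0(0)<d+12b)\le b/(20d)$. Then there are a function $w:\mathbb Z^d\to\{0,\dots,11\}$ and a set $O$, both determined by $\eta_0$, such that:*

1. *$\eta_0-\Delta w\ge-d$ everywhere, and $\eta_0-\Delta w\ge d+16$ off $O$;*
2. *the event $\{x\in O\}$ depends only on $\eta_0$ in $B(x,11)$; and*
3. *$\mathbb P(x\in O)\le d^{-100d^2}$.*

*Proof.* Let $h_j=d+(12-j)b$, and define recursively

$$
U_j=\{x:\eta_j(x)<h_j\}\quad(0\le j\le11),\qquad \eta_{j+1}=\eta_j-\Delta\mathbf 1_{U_j}\quad(0\le j\le10).
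$$

Put $w=\sum_{j=0}^{10}\mathbf 1_{U_j}$ and $O=U_{11}$. Then $\eta_{11}=\eta_0-\Delta w$, and (2) is clear.

We claim that $\eta_j\ge h_j-2d$ for all $j$. This holds for $j=0$, as $h_0\le2d$. If it holds for $j$, then $\eta_j+2d\,\mathbf 1_{U_j}\ge h_j$, and so

$$
\eta_{j+1}(x)\ge h_j-\#\{y\sim x:y\in U_j\}\ge h_j-2d. \tag{5.1}
$$

The claim follows. Since $h_{11}=d+b\ge d+16$, we obtain (1).

By (5.1), every site of $U_{j+1}$ has more than $b$ neighbors in $U_j$. In particular,

$$
\mathbb P(y\in U_1)\le\binom{2d}{b}\Big(\frac b{20d}\Big)^b\le(e/10)^b\le e^{-b}.
$$

Suppose that $x\in U_{11}$, and let $n_i$ be the number of sites of $U_{11-i}$ at graph distance $i$ from $x$. A site at graph distance $i$ has at most $i$ neighbors at distance $i-1$, and its other neighbors are at distance $i+1$. Counting edges gives $(i+1)n_{i+1}\ge(b-i)n_i$ for $0\le i\le9$. As $n_0=1$, we get $n_{10}\ge\binom b{10}$.

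Among these $n_{10}$ sites of $U_1$, we can greedily select

$$
K=\Big\lceil\tbinom b{10}(2d+1)^{-2}\Big\rceil\ge cd^3
$$

sites at mutual graph distances at least $3$. Here $c>0$ is an absolute constant. For any fixed sites at such distances, the events of belonging to $U_1$ are independent. There are at most $(2d)^{10}$ sites at graph distance $10$ from $x$. Thus, for large $d$,

$$
\mathbb P(x\in O)\le\big((2d)^{10}e^{-b}\big)^K\le e^{-cd^3}\le d^{-100d^2}.
$$

This proves (3). ∎

## 6. Proofs of main theorems

*Proof of Theorem 1.3.* Fix a realization of $O$ and $S$ for which the conclusions of Lemmas 2.1 and 4.4 hold. Suppose that $\eta$ satisfies (1.3) and has a stabilizing function $u$. Let $H_m=\{u\le m\}$. We show by induction that $H_m\subset D$ for all $m$, starting from $H_{-1}=\emptyset$.

Assume that $H_{m-1}\subset D$, and let $x\in H_m\setminus X_d$. Then $x\notin O$, and neither $x$ nor any of its neighbors lies in $D$. Hence $u(x)=m$, and $u(y)\ge m$ for all $y\sim x$. By (1.1),

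$$
\eta(x)+\#\{y\sim x:y\notin H_m\}\le\eta(x)+\Delta u(x)\le2d-1 .
$$

In view of (1.3), this implies that $x\notin S$ and that $x$ has fewer than $d-16$ neighbors outside $H_m$. So $H_m$ is blocked in $\mathbb Z^d$. By Lemma 4.4 its components are finite, and by Lemma 3.3 they lie in $D$. This completes the induction.

Since $u$ is finite everywhere, we conclude that $\mathbb Z^d=\bigcup_mH_m\subset D\subset Y$. This contradicts Lemma 4.4. ∎

*Proof of Theorem 1.2.* Let $\mu$ be the law of $\eta(0)$, and let $\mu_1$ be $\mu$ conditioned on $[3d,\infty)$. Take $p=\frac12\mu([3d,\infty))>0$. Then $\mu=(1-p)\mu_0+p\mu_1$ for a probability measure $\mu_0\le2\mu$.

Let $\zeta$ be i.i.d. with law $\mu_0$, and let $S$ be an independent set that contains each site independently with probability $p$. We may construct $\eta$ by setting $\eta=\zeta$ off $S$ and using independent samples from $\mu_1$ on $S$. With $\eta_0=\min(\zeta,2d)$, we have

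$$
\eta\ge\eta_0+d\,\mathbf 1_S .
$$

Since $d+12b\le2d$, the sandpile $\eta_0$ satisfies the hypotheses of Lemma 5.1. Let $w$ and $O$ be given by that lemma; they are independent of $S$. The pair $(O,S)$ satisfies the hypotheses of Theorem 1.3, and

$$
\eta'=\eta_0-\Delta w+d\,\mathbf 1_S
$$

satisfies (1.3). Hence $\eta'$ explodes almost surely. If $u$ were stabilizing for $\eta$, then $u+w$ would be stabilizing for $\eta'$, because $\eta'+\Delta(u+w)\le\eta+\Delta u$. So $\eta$ explodes almost surely. ∎

*Proof of Theorem 1.1.* The lower bound is part of (1.2). For the upper bound, let $\lambda=d+\sqrt{d\log d}+14\sqrt d$ and $b=\lceil\sqrt d\,\rceil$. For large $d$,

$$
t:=\lambda-d-12b\ge\sqrt{d\log d}+\sqrt d .
$$

The Chernoff bound for the lower tail of a Poisson variable gives

$$
\mathbb P(\eta(0)<d+12b)\le\exp\Big(-\frac{t^2}{2\lambda}\Big)\le\exp\Big(-\tfrac12\log d-\sqrt{\log d}+o(1)\Big)=o(d^{-1/2}).
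$$

This is at most $b/(40d)$ for large $d$. The Poisson distribution is unbounded, so Theorem 1.2 shows that $\eta$ explodes almost surely. By monotonicity the same holds for every larger mean, and hence $\lambda_c(d)\le\lambda$. ∎
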